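\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\title[NS correspondence for Real moduli stacks]{On the Narasimhan-Seshadri correspondence for moduli stacks of Real bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\Kh}{\widehat{K}}
\newcommand{\Lt}{\widetilde{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RD}{R_{\mathrm{Dol}}}
\newcommand{\RB}{R_{\mathrm{B}}}
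\newcommand{\RU}{R_{\mathrm{U}}}
\newcommand{\Si}{\Sigma}
\newcommand{\si}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\overline{\partial}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\quot}{/\!\!/}
\newcommand{\ov}[1]{\overline{#1}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety, let $\Si$ be a finite group of holomorphic and anti-holomorphic automorphisms of $X$ and let $\Gh$ be an extension of $\Si$ by a connected complex reductive group $G$. We extend the Narasimhan-Seshadri correspondence for Real and Quaternionic vector bundles over Klein surfaces to Real principal Higgs bundles over $X$. We then show that a correspondence exists before passing to $S$-equivalence classes: the space of framed semi-stable Real Higgs bundles is $G$-equivariantly and real analytically isomorphic to a variety of representations of an orbifold fundamental group. The Dolbeault and Betti stacks are therefore isomorphic as topological stacks, which for trivial $\Si$ answers a question of Davison. The induced homeomorphism of moduli spaces is isotopic to the one given by harmonic metrics. We prove that the two cannot be made equal in general, which answers a question of Simpson in the negative.
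\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background on Real varieties}

Throughout the paper, $X$ is a connected smooth complex projective variety and $\Si$ is a finite group acting faithfully on $X$, each element being holomorphic or anti-holomorphic. The basic example is a Klein surface: $X$ is a curve and $\Si=\{1,\si\}$ with $\si$ anti-holomorphic. Its topological type $(g,n,a)$ records the genus, the number of fixed circles and the orientability of $X/\si$. The trivial group is allowed, and larger groups account for real and complex orbifolds $[X/\Si]$. We fix a $\Si$-invariant polarization and a point $x\in X$ with trivial stabilizer.

Let $G$ be a connected complex reductive group and let
$$1\lra G\lra \Gh\lra\Si\lra1$$
be an extension of Lie groups, so that $\Gh$ acts on $X$. We assume that conjugation by $a\in\Gh$ is holomorphic on $G$ if $a$ is holomorphic on $X$, and anti-holomorphic otherwise. We fix a maximal compact subgroup $\Kh\subset\Gh$ and set $K=\Kh\cap G$.

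\subsection{Real principal bundles}\label{intro_bundles}

The following notion contains the pseudo-real bundles of \cite{BGH} and the twisted equivariant bundles of \cite{BGGM}.

\begin{definition}
A Real $G$-bundle is a holomorphic principal $G$-bundle $P\lra X$ together with an extension of the $G$-action to a right action of $\Gh$, such that $p\mapsto pa$ covers $a^{-1}$ and is holomorphic or anti-holomorphic as $a$ is. A Real Higgs bundle is a Real $G$-bundle with a $\Gh$-invariant section $\theta\in H^0(\ad(P)\otimes\Omega^1_X)$ satisfying $[\theta,\theta]=0$. Its topological type is the isomorphism class of the underlying smooth bundle with its $\Gh$-action. A frame is a point of $P_x$.
\end{definition}

Degrees are prescribed as follows. Let $Z$ be the identity component of the center of $G$. Fix a Real $Z$-bundle $L$, relative to the extension $Z\rtimes\Si$, and an integer $N\geq1$. Set
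$$C=\{z\in Z: z^N=1\},\qquad G'=G/C,$$
so that $z\mapsto z^{1/N}$ is a well-defined homomorphism $Z\lra G'$. For a $G$-bundle $P$, let $P'$ be the $G'$-bundle whose fiber at $y$ consists of the maps $f:L_y\lra P_y/C$ with $f(lz)=f(l)z^{1/N}$. Then $\ad(P')=\ad(P)$, and $P'$ is Real if $P$ is. We say that $(P,\theta)$ is \emph{semi-stable of degree $(L,N)$} if the Higgs vector bundle associated with $(P',\theta)$ and a faithful representation of $G'$ is semi-stable with vanishing rational Chern classes. On a curve, every semi-stable Real Higgs bundle has such a degree (Remark \ref{all_degrees}).

We denote by $\RD$ the set of isomorphism classes of framed semi-stable Real Higgs bundles of degree $(L,N)$. It is a real algebraic set (Section \ref{moduli}), on which $G$ acts by change of frame, and the moduli stack is $[\RD/G]$. Let $\Ga$ be the orbifold fundamental group of $[L/\Si]$. We denote by $\RB$ the set of homomorphisms $\Ga\lra\Gh$ over $\Si$ taking prescribed central values on the fiber of $L$, and by $\RU$ the subset of those with values in $\Kh$ (Definition \ref{def_rep}). The moduli spaces $\RD\quot G$ and $\RB\quot G$ are the Hausdorff spaces of closed orbits (Proposition \ref{closed_orbits}). Finally, $\cM\subset\RD\quot G$ is the moduli space of semi-stable Real bundles, defined by $\theta=0$.

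For example, let $X$ be a Klein surface and let $\Gh$ be generated by $G=\GL(r;\C)$ and an element $j$ with $jgj^{-1}=\ov{g}$ and $j^2=c=\pm1$. Real $G$-bundles are then Real vector bundles if $c=1$ and Quaternionic ones if $c=-1$. Take for $L$ a Real line bundle of degree $d$ and $N=r$. In the notation of \cite{Sch}, we have $\Kh=\U(r)\times_c\Si$, $\Ga=\Ga_d(\Si)$ and $\RU/K=\mathcal{R}_c(r,d)$, and $\cM$ is the union of the spaces $\cM_c(r,d,\vec w)$.

\subsection{The Narasimhan-Seshadri correspondence}

\subsubsection{Position of the problem}

In the example just given, and for $g\geq2$, Schaffhauser proved that $\cM_c(r,d,\vec w)$ is homeomorphic to the corresponding part $\mathcal{R}_c(r,d,\vec w)$ of $\RU/K$ \cite[Theorem 1.3]{Sch}. This is a Real form of the theorem of Narasimhan and Seshadri \cite{NS}, and it builds on \cite{BHH}. Poly-stable pseudo-real principal bundles were related to representations in \cite{BH} for curves and in \cite{BGH} for Higgs bundles over compact K\"ahler manifolds. Homeomorphisms of moduli spaces of Higgs bundles over Klein surfaces were obtained in \cite{BCG} for semi-simple groups. The case of $\GL(r;\C)$ is studied in \cite{SS1,SS2}, together with the connected components of the real loci.

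These correspondences only see poly-stable objects. One would like a correspondence that retains every semi-stable object, its automorphisms and its deformations, in other words an isomorphism of stacks. This is a problem even for trivial $\Si$. Simpson showed that the homeomorphism between the Dolbeault and Betti moduli spaces does not lift to the framed spaces \cite[pp.~38--39]{Si94b}, and asked whether it is induced by a homeomorphism of stacks \cite[\S2]{Si97}. Davison records as an open question whether the two stacks are isomorphic at all as topological stacks, for $\GL(r;\C)$ on a curve \cite[\S1.2]{Da}. In that case their rational Borel-Moore homologies are known to agree \cite{DHS,He}. Azam and Rayan have obtained an equivalence between certain diffeological substacks, which contain all points but not all families \cite{AR1,AR2}.

\subsubsection{Statement of the results}

We begin with moduli spaces.

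\begin{theorem}[The correspondence for moduli spaces]\label{thm_spaces}
Invariant harmonic metrics define a homeomorphism $\RD\quot G\simeq\RB\quot G$ which preserves topological types. It restricts to a homeomorphism $\cM\simeq\RU/K$.
\end{theorem}

\noindent This contains the theorem of \cite{Sch}, with no restriction on the genus, the dimension, or the groups $G$ and $\Si$. It is obtained by descent from Simpson's work. Our main result is the next one. A map between analytic sets is called real analytic if it is locally the restriction of a real analytic map between ambient affine spaces.

\begin{theorem}[The correspondence for moduli stacks]\label{thm_stacks}
There is a $G$-equivariant real analytic isomorphism
$$\Phi:\RD\overset{\simeq}{\lra}\RB$$
which preserves topological types. In particular, $[\RD/G]$ and $[\RB/G]$ are isomorphic as topological stacks. The homeomorphism $\RD\quot G\simeq\RB\quot G$ induced by $\Phi$ is isotopic to that of Theorem \ref{thm_spaces}.
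\end{theorem}

\noindent Thus every semi-stable Real or Quaternionic bundle, poly-stable or not, corresponds to a representation of $\Ga$ with the same automorphism group. The correspondence is continuous in families, and non-isomorphic bundles correspond to non-conjugate representations. For trivial $\Si$, Theorem \ref{thm_stacks} answers Davison's question affirmatively, for all $G$ and in all dimensions. It also identifies the Borel-Moore homologies of the two stacks with arbitrary coefficients.

The map $\Phi$ depends on choices, and it is natural to ask for one that induces the harmonic correspondence exactly. This is impossible, even for the topological spaces underlying the stacks.

\begin{theorem}\label{thm_obstruction}
Let $X$ be a curve of genus $g\geq1$, let $L$ be trivial and let $N=1$. Consider one of the following cases:
\begin{enumerate}
\item[(a)] $\Si$ is trivial and $G=\GL(2;\C)$;
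\item[(b)] $X$ is a Klein surface and the bundles are Real, or Quaternionic, of rank $4$.
\end{enumerate}
Then no homeomorphism between the orbit spaces $\RD/G$ and $\RB/G$ agrees on closed orbits with the correspondence of Theorem \ref{thm_spaces}.
\end{theorem}

\noindent Case (a) is a negative answer to Simpson's question. Our method also strengthens \cite[Corollary 1.4]{Sch}, which is the following statement for moduli spaces.

\begin{corollary}\label{cor_Klein}
The topological stack of semi-stable Real (resp.\ Quaternionic) vector bundles of rank $r$ and degree $d$ over a Klein surface of genus $g\geq2$ depends, up to isomorphism, only on $(g,n,a)$ and $(r,d)$.
\end{corollary}

Here is the plan of the proof. In Section \ref{reps} we construct Real bundles from representations. In Section \ref{moduli} we realize $\RD$ and $\RB$ as the $\Si$-fixed loci in the fibers over $0$ and $1$ of a space $R$ of framed $\la$-connections. Theorem \ref{thm_spaces} is proved in Section \ref{metrics}. In Section \ref{fields} we construct an invariant vector field on $R$ which lifts $\partial/\partial\la$, and we define $\Phi$ as its flow. This is Ehresmann's method, applied to a map that is neither smooth nor proper. Local lifts come from Simpson's formal trivialization \cite[\S9]{Si97}. They are glued with functions on the good quotient of $R$, and rescaling the connections makes the resulting field complete. Cohomological counterparts of this argument appear in \cite{He,Ki}. Theorem \ref{thm_obstruction} is proved in Section \ref{obstruction}.

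The projectivity of $X$ is needed for the algebraic moduli spaces, and we do not treat other compact K\"ahler manifolds. Nor do we treat Higgs bundles for non-complex groups, which are included in \cite{BCG}.

\section{Representations of orbifold fundamental groups}\label{reps}

\subsection{The fundamental group of a Real torus bundle}

Let $\Si$ act on $L$ on the left by $\si l=l\si^{-1}$. Fix $\ell\in L_x$ and a point $\tilde\ell$ above it in the universal cover $\Lt$. The orbifold fundamental group $\Ga$ is the group of all lifts to $\Lt$ of elements of $\Si$. It is an extension of $\Si$ by $\pi_1(L)$. Since $L$ retracts equivariantly onto a compact torus bundle, $\Ga$ is finitely generated, and in the example of Section \ref{intro_bundles} it is the group of the Real Seifert manifold used in \cite{Sch}.

The action of $Z$ on $L$ lifts to an action of its Lie algebra $\fz$ on $\Lt$, written $u\mapsto u+\xi$. For $m$ in the lattice $\Lambda=\ker(\exp:\fz\lra Z)$, let $\iota(m)\in\pi_1(L)$ be the transformation $u\mapsto u-m$.

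\begin{definition}\label{def_rep}
The space $\RB$ consists of the homomorphisms $\chi:\Ga\lra\Gh$ which commute with the projections to $\Si$ and satisfy $\chi(\iota(m))=\exp(m/N)$ for all $m\in\Lambda$. The group $G$ acts on it by conjugation. We set $\RU=\{\chi\in\RB:\chi(\Ga)\subset\Kh\}$.
\end{definition}

\subsection{Construction of Real bundles}

\begin{proposition}\label{monodromy}
There is a natural $G$-equivariant bijection between $\RB$ and the set of isomorphism classes of framed Real $G$-bundles $P$ equipped with an invariant flat holomorphic connection on $P'$.
\end{proposition}

\begin{proof}
Given $\chi$, let $P_\chi$ be the quotient of $\Lt\times\Gh$ by the relations
$$(\ga u,\chi(\ga)a)\sim(u,a)\sim(u+\xi,\exp(-\xi/N)a),\qquad \ga\in\Ga,\ \xi\in\fz.$$
Project $[u,a]$ to $a^{-1}y$, where $y\in X$ is the image of $u$. The condition on $\chi\circ\iota$ says that the two relations agree on $\Lambda$, so $P_\chi$ is a principal $G$-bundle over $X$. Give it the complex structure for which $s(u)=[u,1]$ is holomorphic. Right multiplication by $\Gh$ is then a Real structure, and $s(\tilde\ell)$ is a frame. Since $s(u+\xi)=s(u)\exp(\xi/N)$, the map $s$ defines local sections of $P'_\chi$. They differ by constants, so they are the horizontal sections of an invariant flat connection.

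Conversely, evaluation identifies the pullbacks to $L$ of $P'$ and $P/C$. As $C$ is finite, a flat connection on $P'$ induces one on the pullback of $P$. Let $s:\Lt\lra P$ be the horizontal section whose value at $\tilde\ell$ is the frame. It satisfies $s(u+\xi)=s(u)\exp(\xi/N)$. If the connection is invariant, then for each $\ga\in\Ga$ there is a unique $\chi(\ga)\in\Gh$, with the same image in $\Si$, such that $s(\ga u)\chi(\ga)=s(u)$ for all $u$. Then $\chi\in\RB$, and the two constructions are inverse to each other.
\end{proof}

\begin{remark}\label{all_degrees}
Let $k$ be the exponent of $Z\cap[G,G]$ and let $N=k|\Si|$. Because $|\Si|$ annihilates $H^2(\Si;Z)$, there is a homomorphism $\Gh\lra Z\rtimes\Si$ over $\Si$ which restricts to $z\mapsto z^N$ on $Z$. Given a Real $G$-bundle $P$, let $L$ be the associated Real $Z$-bundle. Then the line bundles associated with $P'$ are torsion. On a curve, this means that $P'$ has vanishing rational Chern classes.
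\end{remark}

\section{Moduli of Real Higgs bundles}\label{moduli}

\subsection{The Hodge moduli space}

For $\la\in\C$, a $\la$-connection on a principal bundle is defined like a holomorphic connection, with the Leibniz rule multiplied by $\la$. All $\la$-connections are assumed integrable. A $0$-connection is a Higgs field, which we require to be semi-stable with vanishing rational Chern classes. A number $t\in\C^*$ acts by $(\la,\nabla)\mapsto(t\la,t\nabla)$. A subscript $\la$ denotes the fiber of a moduli space over $\la$.

A metric on a $G'$-bundle is a smooth reduction to $K/C$. A harmonic bundle is a Higgs bundle with a metric such that $\partial+\db+\theta+\theta^*$ is flat, where $\partial+\db$ is the Chern connection. For every $\la$, it defines a holomorphic structure with a $\la$-connection,
\begin{equation}\label{twistor}
(\db+\la\theta^*,\ \la\partial+\theta).
\end{equation}
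We then say that the metric is harmonic for this $\la$-connection. The $\la$-connection and the metric determine the harmonic bundle. We use the following results, which hold for every reductive group in place of $G'$.

\begin{theorem}[Simpson]\label{Simpson}
\leavevmode
\begin{enumerate}
\item The $G'$-bundles with a $\la$-connection and a frame at $x$ have no non-trivial automorphisms, and have a fine moduli scheme $R'\lra\mathbb{A}^1$ of finite type. It has a quasi-projective good quotient $M'$ by $G'$. Monodromy is a complex analytic isomorphism $R'_1\simeq\Hom(\pi_1(X),G')$.
\item For every $z\in M'$, the limit $\lim_{t\to0}tz$ exists. The $\C^*$-fixed locus of $M'$ is compact.
\item A point of $R'$ has a closed orbit if and only if it admits a harmonic metric. In that case its automorphisms are parallel for the Chern connection, form the complexification of the group of those preserving the metric, and act transitively on its harmonic metrics. Formula \eqref{twistor} defines a homeomorphism $M'_0\times\C\simeq M'$.
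\item A sequence of harmonic bundles whose classes stay in a compact subset of $M'_0$ has a subsequence which, after isometric identifications, converges in $C^\infty$ to a harmonic bundle.
\item If points of $R'$ are represented on a fixed smooth bundle by operators and frames which converge in $C^\infty$ to those of a point of $R'$, then they converge to that point in the classical topology.
\end{enumerate}
\end{theorem}

\noindent For (1), see \cite[\S\S6, 7, 9]{Si94b} and \cite[Proposition 4.1]{Si97}. For (2), see \cite[\S10]{Si97} and the properness of the Hitchin map \cite{Si94b}. For (3), see \cite{Si92}, \cite[\S4]{Si97} and also \cite{Mo}. Statement (4) is the compactness theorem of \cite[\S2]{Si92} and \cite[\S7]{Si94b}, followed by elliptic regularity. Statement (5) is in \cite[\S5]{Si94a} for linear groups, and $R'$ is a closed subscheme of the corresponding scheme for a linear group \cite[\S9]{Si94b}.

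\subsection{Real bundles as fixed points}

To make $\Si$ act, we frame bundles along the whole orbit $O=\Si x$. An \emph{$O$-frame} of a $G$-bundle $P$ is a $G$-equivariant bijection $\beta:\Gh\lra P|_O$ with $\beta(a)\in P_{a^{-1}x}$. It induces a frame $\beta'$ of $P'$ along $O$, given by $\beta'(a)(\ell a)=\beta(a)$ modulo $C$.

Let $\GG$ be the group of bijections of $\Gh$ which commute with right multiplication by $G$ and preserve each coset. A choice of coset representatives identifies it with a product of $|\Si|$ copies of $G$. It acts simply transitively on the $O$-frames of $P$. The bijections preserving $\Kh$ form a maximal compact subgroup $\KK$.

\begin{proposition}\label{def_R}
The triples $(P,\nabla,\beta)$, where $P$ is a $G$-bundle, $\nabla$ is a $\la$-connection on $P'$ and $\beta$ is an $O$-frame, have a fine moduli scheme $R$. The morphism $R\lra R'$ is smooth and affine. There is a good quotient $\pi:R\lra M$ by $\GG$, with $M$ finite over $M'$. A point of $R$ has a closed orbit if and only if its image in $R'$ does. Statement (5) of Theorem \ref{Simpson} holds for $R$.
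\end{proposition}

\begin{proof}
Adding frames of $P'$ at the other points of $O$ gives a principal bundle $R''\lra R'$, whose group is a power of $G'$. The bundle $P'$ determines $P/C$, and it remains to lift $P/C$ and its frames to $G$. The obstruction lies in $H^2(X,O;C)$. When lifts exist, they have no automorphisms and form a torsor under the finite group $H^1(X,O;C)$. These groups are locally constant in families, so $R$ is finite \'etale over $R''$. The assertions on quotients and closed orbits follow.

Now suppose that the operators and frames of points $y_i\in R$ converge in $C^\infty$ to those of $y$. The images in $R'$ converge. Trivialize smoothly the universal family near the image of $y$. This gives gauge transformations $f_i$ of $P'$, with $f_i(x)\to1$, which carry the operators of $y_i$ to those of the universal family. The latter also converge to the operators of $y$.

In a faithful representation, the $f_i$ therefore solve linear elliptic equations with convergent coefficients. So every subsequence of $f_i/\sup|f_i|$ has a further subsequence converging to a non-zero endomorphism $f$ of the limiting $\la$-connection. We have $f(x)\neq0$, for otherwise $1+f$ would have determinant $1$ and would be a non-trivial automorphism of a framed object. Hence $(f_i)$ is bounded. By the same rigidity, its only possible limit is the identity. Thus the frames converge at all points of $O$ and, for large $i$, $f_i$ lifts to a gauge transformation of $P$ close to the identity. This means that $y_i\to y$.
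\end{proof}

For $a\in\Gh$, let $P^a$ be the total space of $P$, with its complex structure conjugated if $a$ is anti-holomorphic, with its projection composed with $a^{-1}$, and with the action $p*g=p\,aga^{-1}$. Set $\beta^a(b)=\beta(ba^{-1})$. The Real structure of $L$ identifies $(P^a)'$ with $(P')^a$, so $\nabla$ induces a $\la$-connection, or a $\ov\la$-connection, on $(P^a)'$. If $a\in G$, then $p\mapsto pa$ is an isomorphism from the new triple to the old one.

We obtain an action of $\Si$ on $R$ by algebraic and anti-algebraic automorphisms. It commutes with scaling by real numbers, and it normalizes the actions of $\GG$ and $\KK$. Here $\Si$ acts on $\GG$ through conjugation by right translations, so $\GG^\Si=G$ and $\KK^\Si=K$, acting on $\Gh$ by left translations.

\begin{proposition}\label{fixed}
For $\la\in\R$, the set $R_\la^\Si$ parametrizes framed Real $G$-bundles with an invariant $\la$-connection on $P'$. In particular $R_0^\Si=\RD$. Monodromy is a $G$-equivariant real analytic isomorphism $R_1^\Si\simeq\RB$.
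\end{proposition}

\begin{proof}
At a fixed point there is, for each $a\in\Gh$, a unique isomorphism of triples $f_a:P^a\lra P$. It satisfies $f_a(\beta(b))=\beta(ba)$. By uniqueness, $f_{ab}=f_b\circ f_a$, and $f_g$ is the given action of $g$ when $g\in G$. So the $f_a$ form a Real structure, and $\beta(1)$ is a frame. Conversely, a frame $p$ of a Real bundle defines the $O$-frame $\beta(b)=pb$, and the resulting point is fixed.

For the last assertion, consider parallel transport in the pullback of $P$ along paths of $L$ joining points of $\Si\ell$. It defines a holomorphic bijection from $R_1$ to the affine variety of such transport data having the prescribed values on the fibers of $L$. These two spaces are obtained from the two sides of the isomorphism in Theorem \ref{Simpson}(1) by adding frames and passing to finite \'etale covers, so the bijection is biholomorphic. On the fixed locus, the transport data and the homomorphism $\chi$ of Proposition \ref{monodromy} determine each other through multiplication by fixed coset representatives in $\Gh$. This is real analytic in both directions.
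\end{proof}

\subsection{Closed orbits}

We write $R_\R$ for the part of $R$ on which $\la$ is real. From now on, all topologies are the classical ones.

\begin{proposition}\label{closed_orbits}
A point of $R_\R^\Si$ has a closed $G$-orbit if and only if it has a closed $\GG$-orbit. The closure of each $G$-orbit contains a unique closed one. With the resulting quotient topology, the space $R_\R^\Si\quot G$ of closed orbits is Hausdorff, and closed invariant subsets of $R_\R^\Si$ have closed images in it.
\end{proposition}

\begin{proof}
The quasi-projective scheme $M$ is covered by $\Si$-invariant affine open sets, and we may work over one of them. Its preimage embeds $\GG$-equivariantly as a closed subset of a vector space $V$ on which $\Si$ acts compatibly, by linear and anti-linear maps. Choose a Hermitian norm invariant under $\KK$ and $\Si$. We apply the theory of Richardson and Slodowy \cite{RS} to the real reductive group $G$ acting on $V^\Si$. It gives all the assertions except the first. It also says that an orbit is closed if and only if it contains a critical point of the norm along the orbit.

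For $y\in V^\Si$, the derivative of the squared norm at $y$ is a $\Si$-invariant real linear form on the Lie algebra of $\GG$. It vanishes if it vanishes on the invariant part, which is the Lie algebra of $G$. So a closed $G$-orbit lies in a closed $\GG$-orbit. Conversely, averaging over $\Si$ shows that the tangent space of $(\GG y)^\Si$ at each point is that of the $G$-orbit. The $G$-orbits are therefore open, hence closed, in $(\GG y)^\Si$.
\end{proof}

\section{Invariant harmonic metrics}\label{metrics}

Let $\cH\subset R_0$ be the set of triples for which $P'$ has a harmonic metric whose reduction contains $\beta'(\Kh)$. That metric is unique, by Theorem \ref{Simpson}(3). A holomorphic structure on $P'$ determines one on the smooth bundle $P$, so \eqref{twistor} defines a map
$$\eta:\cH\times\C\lra R.$$
It is $\KK$-equivariant, and $\eta(\cdot,\la)$ is $\Si$-equivariant for real $\la$.

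\begin{lemma}\label{proper}
The map $\eta$ is continuous, and its composition with $R\lra M'$ is proper.
\end{lemma}

\begin{proof}
Let $y_i\in\cH$ have images in a compact subset of $M'_0$. We use Theorem \ref{Simpson}(4), the finiteness of the number of lifts to $G$, and the compactness of $\KK$. After passing to a subsequence, the operators and frames of $y_i$ converge in $C^\infty$ to those of some $y\in\cH$. By Proposition \ref{def_R}, $\eta(y_i,\la_i)\to\eta(y,\la)$ whenever $\la_i\to\la$. In particular $y_i\to y$. This shows that $\cH\lra M'_0$ is proper and that $\eta$ is continuous. We conclude with the homeomorphism $M'_0\times\C\simeq M'$.
\end{proof}

\begin{proposition}\label{harmonic_triv}
The map $\eta$ induces a homeomorphism
$$(\cH^\Si/K)\times\R\overset{\simeq}{\lra}R_\R^\Si\quot G.$$
\end{proposition}

\begin{proof}
The points of $\cH^\Si$ are the Real Higgs bundles with an invariant harmonic metric and a unitary frame. By Propositions \ref{def_R} and \ref{closed_orbits}, their images under $\eta$ have closed orbits.

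Let $y\in R_\la^\Si$ have a closed orbit. By Theorem \ref{Simpson}(3), its harmonic metrics form the quotient of a complex reductive group by a maximal compact subgroup. This is a symmetric space of non-positive curvature, with geodesics $t\mapsto\exp(t\xi)h$, where $\xi$ is an infinitesimal automorphism which is self-adjoint for $h$. The Real structure makes $\Si$ act on it. The action is isometric for the $L^2$ metric built from an invariant volume form on $X$ and a $\Gh$-invariant metric on $G/K=\Gh/\Kh$. By Cartan's fixed point theorem, there is an invariant harmonic metric. Changing the frame by an element of $G$ makes it unitary. So our map is surjective.

If $h$ and $\exp(\xi)h$ are two invariant harmonic metrics, the geodesic joining them is unique, so $\xi$ is invariant. Then $\exp(\xi)$ is an automorphism of $P$ which preserves the Real structure and $\nabla$, and which carries one metric to the other. The two Real harmonic bundles are thus isomorphic, and their unitary frames differ by an element of $K$. So our map is injective.

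It is continuous, its target is Hausdorff, and its composition with the map to $M'$ is proper by Lemma \ref{proper}. It is therefore closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_spaces}]
Restricting Proposition \ref{harmonic_triv} to $\la=0$ and $\la=1$ gives
$$\RD\quot G\simeq\cH^\Si/K\simeq\RB\quot G,$$
and $\eta$ does not change the underlying smooth bundle. If $\theta=0$, the flat connection preserves the invariant metric, so the monodromy lies in $\RU$. Conversely, if $\chi\in\RU$, the constant metric on $P'_\chi$ is invariant and harmonic, with $\theta=0$. Hence $\eta(\cdot,1)$ is a continuous $K$-equivariant bijection from $\cH^\Si\cap\{\theta=0\}$ to $\RU$. Its source is compact, because it is closed in $\cH$ and lies over the $\C^*$-fixed locus of $M'$. So it is a homeomorphism, and $\cM\simeq\RU/K$.
\end{proof}

\section{Invariant vector fields}\label{fields}

\subsection{Flows over a good quotient}\label{general}

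In this subsection, $R$ is any complex scheme of finite type with an action of a reductive group $\GG$ and a quasi-projective good quotient $\pi:R\lra M$, and $\la$ is an invariant regular function. The group $\Si$ acts by algebraic and anti-algebraic automorphisms which normalize $\GG$, with $\la\circ\si=\la$ or $\ov\la$ accordingly. Recall that $\pi$ sends closed invariant sets to closed sets in the classical topology \cite{Ne}. In particular, continuous invariant functions on $R$ come from continuous functions on $M$.

\begin{definition}
An admissible field on $R$ is an assignment of a Zariski tangent vector $v(y)$ to each point $y$, which is locally of the form $\sum f_ju_j$. Here the $u_j$ are holomorphic vector fields, meaning derivations of the sheaf of holomorphic functions, and the $f_j$ are complex-valued real analytic functions.
\end{definition}

\noindent Admissible fields are preserved by sums and by holomorphic or anti-holomorphic automorphisms.

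\begin{lemma}\label{flow}
An admissible field $v$ has a unique local flow, which is real analytic. Suppose that $v$ is $\GG$-invariant and that $\ga:[0,T)\lra R$ is an integral curve, with $T<\infty$, whose image in $M$ is relatively compact. Then $\ga$ extends beyond $T$.
\end{lemma}

\begin{proof}
Embed $R$ locally in $\C^n$, with ideal generated by $e=(e_1,\dots,e_k)$. The $u_j$ extend to holomorphic vector fields preserving this ideal, and the $f_j$ extend to real analytic functions. Along a solution of $\dot z=\sum f_j(z)u_j(z)$, the vector $e(z)$ satisfies a homogeneous linear differential equation. So it vanishes identically if it vanishes at one time. The ambient flow therefore preserves $R$, which proves the first assertion.

For the second, choose $t_i\to T$ such that $\pi(\ga(t_i))$ converges to some $z\in M$. Let $y$ lie in the closed orbit above $z$. Let $W$ be an open neighborhood of $y$ on which the flow is defined for times less than some $\delta>0$ in absolute value. By invariance, the same holds on $\GG W$. Every orbit in $\pi^{-1}(z)$ has $y$ in its closure, so $\pi^{-1}(z)\subset\GG W$. The closed set $\pi(R\setminus\GG W)$ thus misses $z$. For large $i$, we get $\ga(t_i)\in\GG W$ and $T-t_i<\delta$, so $\ga$ extends.
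\end{proof}

\begin{lemma}\label{lift}
Suppose that, at each point $y$ with closed orbit, the completed local ring $\widehat\cO_{R,y}$ has a continuous derivation $u$ such that $u(\la)$ is a unit. Then there is an admissible field $v_0$, invariant under $\GG$ and $\Si$, with $d\la(v_0)=1$.
\end{lemma}

\begin{proof}
Let $\cT=\mathcal{H}om(\Omega_R,\cO_R)$ be the sheaf of algebraic vector fields. The image of the map $\cT\lra\cO_R$, $u\mapsto u(\la)$, is an invariant coherent ideal. Its formation commutes with completion, so its zero set contains no closed orbit. Being closed and invariant, this set is empty.

Since $\pi$ is affine and $\GG$ is reductive, the map $(\pi_*\cT)^\GG\lra\cO_M$ is a surjection of quasi-coherent sheaves. After twisting by a sufficiently ample line bundle, we find global sections $u_1,\dots,u_p$ of the source whose images $s_j=u_j(\la)$ have no common zero. In a local trivialization of the line bundle, set
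$$v=\frac{\sum_j\ov{s_j}\,u_j}{\sum_j|s_j|^2}.$$
This does not depend on the trivialization. It is admissible and $\GG$-invariant, and $d\la(v)=1$. The transforms of $v$ under $\Si$ have the same three properties, and we let $v_0$ be their average.
\end{proof}

\subsection{Local triviality of the Hodge family}

We return to the scheme $R$ of Proposition \ref{def_R}. The next statement is essentially Simpson's \cite[\S9]{Si97}. We include the argument because we need it for framed objects.

\begin{proposition}\label{formal}
The scheme $R$ satisfies the hypothesis of Lemma \ref{lift}.
\end{proposition}

\begin{proof}
Where $\la\neq0$, the generator of the $\C^*$-action satisfies $u(\la)=\la$. Since $R\lra R'$ is smooth, it remains to treat a point $y\in R'_0$ with closed orbit. Choose a harmonic metric. Let $\cA^\bullet$ be the graded Lie algebra of smooth forms with values in the adjoint bundle, and let
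$$D''=\db+\theta,\qquad D'=\partial+\theta^*.$$
These are anti-commuting derivations of square zero. By the principle of two types \cite[Lemma 2.2]{Si92}, the inclusion $(\ker D',D'')\subset(\cA^\bullet,D'')$ is a quasi-isomorphism.

Let $A$ be a local Artin $\C$-algebra with maximal ideal $\fm$, and let $\la\in\fm$. The deformations of the underlying Higgs bundle as a $\la$-connection over $A$ are the operators $D''+\la D'+\omega$ of square zero, with $\omega\in\cA^1\otimes\fm$, up to the action of $\exp(\cA^0\otimes\fm)$. They form the Maurer-Cartan groupoid of the target of the inclusion of nilpotent differential graded Lie algebras
$$(\ker D'\otimes\fm,\ D'')\lra(\cA^\bullet\otimes\fm,\ D''+\la D').$$
Because $\la\in\fm$, this inclusion is a quasi-isomorphism on the graded pieces of the $\fm$-adic filtration. By the Goldman-Millson theorem, in its filtered form \cite{GM,DR}, such a map induces an equivalence of Maurer-Cartan groupoids.

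The equivalence is natural in $(A,\la)$ and commutes with evaluation of gauge transformations at $x$. It therefore induces a bijection on isomorphism classes of framed deformations. The source does not involve $\la$. Hence $\widehat\cO_{R',y}\simeq\widehat\cO_{R'_0,y}[[\la]]$, and we take $u=\partial/\partial\la$.
\end{proof}

\subsection{A complete field}

The field $v_0$ might leave every compact subset of $M$ in finite time. We correct this by rescaling. Smooth functions on $M$ are understood as restrictions of smooth functions in local embeddings, and functions on $M$ are also regarded as functions on $R$.

\begin{lemma}\label{exhaustion}
There are a proper $\Si$-invariant smooth function $\varphi:M\lra[1,\infty)$ and a compact set $Y\subset M$ such that $\varphi(sz)=s\varphi(z)$ for all $z\notin Y$ and $s\geq1$.
\end{lemma}

\begin{proof}
By Theorem \ref{Simpson}(2) and the finiteness of $M\lra M'$, there is a relatively compact $\Si$-invariant open set $U\subset M$ such that, for each $z$, we have $tz\in U$ for all small $t>0$.

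We claim that $Q^*:=(0,1]\cdot Q$ is compact for every compact set $Q\supset U$. By compactness, there is $\delta>0$ such that each $z\in Q$ satisfies $t_zz\in U$ for some $t_z\in[\delta,1/2]$. For $t<\delta$, we have $tz=(t/t_z)(t_zz)$ with $t_zz\in Q$ and $2t\leq t/t_z\leq1$. Iterating gives $Q^*=[\delta,1]\cdot Q$, which proves the claim.

Choose a $\Si$-invariant smooth function $\psi:M\lra[0,1]$ with compact support, equal to $1$ on $(\ov U)^*$. Set $Y=(\operatorname{supp}\psi)^*$ and
$$\varphi(z)=1+\int_0^1\big(1-\psi(tz)\big)\frac{dt}{t^2}.$$
Each point has a neighborhood $W$ with $t_0W\subset U$ for some $t_0>0$. On $W$, the integrand vanishes for $t\leq t_0$. So $\varphi$ is smooth. If $z\notin Y$, then $tz\notin Y$, hence $\psi(tz)=0$, for all $t\geq1$. For $s\geq1$, we obtain
$$\varphi(sz)=1+s\int_0^s\big(1-\psi(tz)\big)\frac{dt}{t^2}=1+s\big(\varphi(z)-1\big)+(s-1)=s\varphi(z).$$
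In particular $\varphi\geq s$ outside the compact set $sY$, so $\varphi$ is proper.
\end{proof}

\begin{proposition}\label{complete}
There is an admissible field $v$ on $R$, invariant under $\GG$ and $\Si$, which satisfies $d\la(v)=1$ and whose flow is defined for all real times.
\end{proposition}

\begin{proof}
Let $v_0$ be given by Lemma \ref{lift} and Proposition \ref{formal}. Denote by $m_t$ the action of $t>0$ on $R$, and set
$$v_t(y)=t\,(dm_t)^{-1}\big(v_0(m_ty)\big).$$
Since $\la\circ m_t=t\la$, we have $d\la(v_t)=1$ for all $t$.

Fix $b>\max_Y\varphi$. There is a real analytic function $\tau$ on $M$ with
$$b\leq\tau\varphi\leq2b.$$
Indeed, $M$ embeds real analytically as a closed subset of an open set of some $\R^n$. On that open set, a continuous extension of $\log\varphi$ can be uniformly approximated by real analytic functions \cite{Wh}. We now define
$$w(y)=v_{\tau(y)}(y).$$
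This field is $\GG$-invariant and satisfies $d\la(w)=1$. To see that it is admissible, write $v_0=\sum f_ju_j$ locally. Then $(y,t)\mapsto t(dm_t)^{-1}u_j(m_ty)$ is a holomorphic vector field on an open subset of $R\times\C^*$, tangent to the first factor. By flat base change, it is locally a combination of holomorphic vector fields on $R$ with coefficients holomorphic in $(y,t)$. Substituting $t=\tau(y)$ makes these coefficients real analytic.

We claim that the derivative $w\varphi$ of $\varphi$ along $w$ is bounded. The functions $w\varphi$ and $v_0\varphi$ are continuous and $\GG$-invariant, so they are bounded over the compact set $\{\varphi\leq2b\}\subset M$. Let $z=\pi(y)$ satisfy $\varphi(z)>2b$, and put $t=\tau(z)<1$.

First, $tz\notin Y$. Otherwise, let $t_1\in[t,1)$ be maximal with $t_1z\in Y$. Lemma \ref{exhaustion} and continuity would give $\varphi(t_1z)=t_1\varphi(z)\geq b$, contrary to the choice of $b$. It follows that $\varphi\circ m_t^{-1}=t^{-1}\varphi$ near $tz$. Therefore
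$$(w\varphi)(y)=(v_t\varphi)(y)=(v_0\varphi)(m_ty),\qquad \varphi(tz)=t\varphi(z)\leq2b,$$
and the claim follows.

Let $v$ be the average of the transforms of $w$ under $\Si$. Since $\varphi$ is $\Si$-invariant, $v\varphi$ is bounded too. So $\varphi$ stays bounded in finite time along the integral curves of $v$ and $-v$. As $\varphi$ is proper on $M$, Lemma \ref{flow} shows that these curves are defined for all times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_stacks}]
Let $(\Phi_s)_{s\in\R}$ be the flow of $v$. It is real analytic, commutes with $\GG$ and $\Si$, and satisfies $\la\circ\Phi_s=\la+s$. It therefore gives a $G$-equivariant real analytic isomorphism
\begin{equation}\label{triv}
R_0^\Si\times\R\overset{\simeq}{\lra}R_\R^\Si,\qquad(y,s)\longmapsto\Phi_s(y).
\end{equation}
By Proposition \ref{fixed}, $\Phi_1$ followed by monodromy is a $G$-equivariant real analytic isomorphism $\Phi:\RD\lra\RB$. A flow line carries a continuous family of Real bundles, so the topological type is constant along it.

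Finally, \eqref{triv} and Proposition \ref{harmonic_triv} give two homeomorphisms over $\R$ from $(\RD\quot G)\times\R$ to $R_\R^\Si\quot G$. Denote their restrictions over $s$ by $\ov\Phi_s$ and $\ov\eta_s$. Both are the identity for $s=0$. Then $\ov\eta_1\circ\ov\eta_s^{\,-1}\circ\ov\Phi_s$, for $0\leq s\leq1$, is an isotopy from $\ov\eta_1$ to $\ov\Phi_1$.
\end{proof}

\subsection{Variation of the Klein surface}

\begin{proof}[Proof of Corollary \ref{cor_Klein}]
Let $S$ be the smooth variety of tricanonically embedded curves of genus $g$ with two distinct marked points. Give it the real structure which conjugates the curve and exchanges the points. A real point of $S$ is an embedded Klein surface with a non-real point $x$.

Let $R\lra S$ now denote the moduli scheme of semi-stable vector bundles of rank $r$ and degree $d$, framed at the two points. It has a good quotient by $\GL(r;\C)^2$ which is projective over $S$ \cite[\S\S1, 4]{Si94a}. It is smooth over $S$, since deformations of bundles on curves are unobstructed. As in Proposition \ref{fixed}, $\Si$ acts on $R$, and for $p\in S(\R)$ the stack under consideration is $[R_p^\Si/G]$.

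Choose real \'etale coordinates on $S$ near $p$. Any nearby real point is joined to $p$ by finitely many segments, along each of which a single coordinate $\la$ varies. Restrict $R$ to the smooth real curve in $S$ that contains such a segment. By smoothness, Lemma \ref{lift} gives a field $v_0$, whose integral curves project to those of $\partial/\partial\la$. By projectivity and Lemma \ref{flow}, they run over the whole segment in both directions. The flow identifies equivariantly the fixed loci above the two endpoints.

So the isomorphism class of $[R_p^\Si/G]$ is locally constant on $S(\R)$. It depends neither on the embedding nor on $x$, so it is locally constant on the moduli space of Klein surfaces. The Klein surfaces of type $(g,n,a)$ form a connected subset of that space \cite{SeSi,dGF}.
\end{proof}

\section{The obstruction to an exact lift}\label{obstruction}

The example below is of the same kind as Simpson's \cite[pp.~38--39]{Si94b}. The additional point is that it obstructs homeomorphisms of orbit spaces, which need not come from maps of framed spaces.

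\begin{proof}[Proof of Theorem \ref{thm_obstruction}]
Let $\kappa$ be a unitary character of $\pi_1(X)$ and let $L_\kappa$ be the associated line bundle. For a character $\mu$, write $\mu^\si=\ov{\mu\circ\si_*}$ in case (b). In that case we choose $\kappa\neq\kappa^\si$, which is possible because $\si$ acts anti-holomorphically on the Jacobian. Let $\alpha$ be a non-zero anti-holomorphic $1$-form. For $\eps\in\C$, let $F_\eps$ be the bundle $L_\kappa\otimes\C^2$ with the holomorphic structure
$$\db+\alpha\begin{pmatrix}\eps&1\\0&0\end{pmatrix}.$$
The bundle $F_0$ is a non-split extension of $L_\kappa$ by itself. For $\eps\neq0$, the bundle $F_\eps$ is poly-stable, with unitary monodromy $\kappa\oplus\kappa\mu_\eps$, where
$$\mu_\eps(\ga)=\exp\Big(\pm\int_\ga(\eps\alpha-\ov\eps\,\ov\alpha)\Big)$$
and the sign depends only on conventions.

In case (a), set $E_\eps=F_\eps$. In case (b), set $E_\eps=F_\eps\oplus\ov{\si^*F_\eps}$, with the Real or Quaternionic structure that exchanges the summands. With zero Higgs field and a constant frame, $E_\eps$ depends continuously on $\eps$ in $\RD$, by Proposition \ref{def_R}. Its orbit is closed exactly when $\eps\neq0$.

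Suppose that $\Psi:\RD/G\lra\RB/G$ is a homeomorphism which agrees with Theorem \ref{thm_spaces} on closed orbits. Let $\chi$ represent $\Psi(E_0)$. Its orbit is not closed, so by Proposition \ref{closed_orbits} its restriction $\varrho$ to $\pi_1(X)$ is not semi-simple. Let $\eps_n\to0$ with $\eps_n\neq0$. The map $\RB\lra\RB/G$ is open, so the points $\Psi(E_{\eps_n})$ have representatives converging to $\chi$. Their restrictions $\varrho_n$ to $\pi_1(X)$ are conjugate to the unitary monodromies of $E_{\eps_n}$.

In case (a), set $q_n=q=1$. In case (b), choose $\ga_0$ with $\kappa(\ga_0)\neq\kappa^\si(\ga_0)$. Let $q_n$ be the spectral projector of $\varrho_n(\ga_0)$ for the eigenvalues close to $\kappa(\ga_0)$. It commutes with $\varrho_n$, and it converges to the corresponding projector $q$ of $\varrho(\ga_0)$. The representation $\varrho$ fails to be semi-simple on the image of $q$ or on its kernel. The two summands of $E_\eps$ play symmetric roles, up to replacing $(\kappa,\alpha,\eps)$ with $(\kappa^\si,\ov{\si^*\alpha},\ov\eps)$. We may therefore assume that it fails on the image of $q$.

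Let $\ga_1,\dots,\ga_{2g}$ be standard generators of $\pi_1(X)$. On the image of $q_n$, the representation $\varrho_n$ is isomorphic to $\kappa\oplus\kappa\mu_{\eps_n}$. If $p_n$ is the projector onto the second summand, then
$$\big(\kappa(\ga_j)^{-1}\varrho_n(\ga_j)-1\big)q_n=\big(\mu_{\eps_n}(\ga_j)-1\big)p_n,\qquad 1\leq j\leq 2g.$$
View both sides as tensors in $\C^{2g}\otimes\mathrm{End}(\C^r)$, where $r$ is $2$ or $4$. The left-hand side converges to a non-zero tensor that depends only on $\varrho$. The right-hand side is decomposable. So the line spanned by $(\mu_{\eps_n}(\ga_j)-1)_j$ converges to a line in $\C^{2g}$ which does not depend on the sequence $(\eps_n)$.

For $\eps_n=1/n$, this limit is spanned by the periods of $\alpha-\ov\alpha$. For $\eps_n=i/n$, it is spanned by those of $\alpha+\ov\alpha$. The classes of $\alpha$ and $\ov\alpha$ in $H^1(X;\C)$ are linearly independent, so the two lines differ. This contradiction proves the theorem.
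\end{proof}

\begin{thebibliography}{BGGM}

\bibitem[AR1]{AR1} M.~Azam and S.~Rayan, \emph{A diffeological perspective on non-Abelian Hodge theory}, arXiv:2606.16772.

\bibitem[AR2]{AR2} M.~Azam and S.~Rayan, \emph{Diffeological non-Abelian Hodge theory: relative harmonic metrics and deformation theory}, arXiv:2607.18989.

\bibitem[BGGM]{BGGM} G.~Barajas, O.~Garc\'ia-Prada, P.~B.~Gothen and I.~Mundet i Riera, \emph{Non-connected Lie groups, twisted equivariant bundles and coverings}, arXiv:2208.09022.

\bibitem[BCG]{BCG} I.~Biswas, L.~A.~Calvo and O.~Garc\'ia-Prada, \emph{Real Higgs pairs and non-abelian Hodge correspondence on a Klein surface}, arXiv:1904.10878.

\bibitem[BGH]{BGH} I.~Biswas, O.~Garc\'ia-Prada and J.~Hurtubise, \emph{Pseudo-real principal Higgs bundles on compact K\"ahler manifolds}, Ann. Inst. Fourier \textbf{64} (2014).

\bibitem[BHH]{BHH} I.~Biswas, J.~Huisman and J.~Hurtubise, \emph{The moduli space of stable vector bundles over a real algebraic curve}, Math. Ann. \textbf{347} (2010).

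\bibitem[BH]{BH} I.~Biswas and J.~Hurtubise, \emph{Principal bundles over a real algebraic curve}, Comm. Anal. Geom. \textbf{20} (2012).

\bibitem[Da]{Da} B.~Davison, \emph{Nonabelian Hodge theory for stacks and a stacky P=W conjecture}, arXiv:2112.10830.

\bibitem[DHS]{DHS} B.~Davison, L.~Hennecart and S.~Schlegel Mejia, \emph{BPS Lie algebras for totally negative 2-Calabi-Yau categories and nonabelian Hodge theory for stacks}, arXiv:2212.07668.

\bibitem[DR]{DR} V.~Dolgushev and C.~Rogers, \emph{A version of the Goldman-Millson theorem for filtered $L_\infty$-algebras}, J. Algebra \textbf{430} (2015).

\bibitem[dGF]{dGF} O.~de Gaay Fortman, \emph{Real moduli spaces and density of non-simple real abelian varieties}, arXiv:2008.12976.

\bibitem[GM]{GM} W.~Goldman and J.~Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES \textbf{67} (1988).

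\bibitem[He]{He} L.~Hennecart, \emph{Nonabelian Hodge isomorphisms for stacks and cohomological Hall algebras}, arXiv:2307.09920.

\bibitem[Ki]{Ki} T.~Kinjo, \emph{Decomposition theorem for good moduli morphisms}, arXiv:2407.06160.

\bibitem[Mo]{Mo} T.~Mochizuki, \emph{Kobayashi-Hitchin correspondence for tame harmonic bundles II}, Geom. Topol. \textbf{13} (2009).

\bibitem[NS]{NS} M.~S.~Narasimhan and C.~S.~Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. \textbf{82} (1965).

\bibitem[Ne]{Ne} A.~Neeman, \emph{The topology of quotient varieties}, Ann. of Math. \textbf{122} (1985).

\bibitem[RS]{RS} R.~W.~Richardson and P.~Slodowy, \emph{Minimum vectors for real reductive algebraic groups}, J. London Math. Soc. \textbf{42} (1990).

\bibitem[Sch]{Sch} F.~Schaffhauser, \emph{On the Narasimhan-Seshadri correspondence for Real and Quaternionic vector bundles}, J. Differential Geom. \textbf{105} (2017).

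\bibitem[SS1]{SS1} F.~Schaffhauser and T.~Scognamiglio, \emph{Real Bialynicki-Birula flows in moduli spaces of Higgs bundles}, arXiv:2507.18613.

\bibitem[SS2]{SS2} F.~Schaffhauser and T.~Scognamiglio, \emph{Connected components of real loci in moduli spaces of vector and Higgs bundles over a Klein surface}, arXiv:2607.20161.

\bibitem[SeSi]{SeSi} M.~Sepp\"al\"a and R.~Silhol, \emph{Moduli spaces for real algebraic curves and real abelian varieties}, Math. Z. \textbf{201} (1989).

\bibitem[Si92]{Si92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992), 5--95.

\bibitem[Si94a]{Si94a} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES \textbf{79} (1994), 47--129.

\bibitem[Si94b]{Si94b} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES \textbf{80} (1994), 5--79.

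\bibitem[Si97]{Si97} C.~Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997), arXiv:alg-geom/9604005.

\bibitem[Wh]{Wh} H.~Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. \textbf{36} (1934).

\end{thebibliography}

\end{document}
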